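\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
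\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title{\textbf{Tilting equivalences, orders, and the rationality of conic bundles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an order on a complex projective surface which has a tilting object or a full exceptional collection has rational centre and negative Kodaira dimension. No stability hypothesis is needed. It follows that a standard conic bundle threefold is rational if its Clifford component has a full exceptional collection, whatever the base surface.
\end{abstract}

\section{Introduction}
How much birational geometry is forced by a derived equivalence with a finite dimensional algebra? Orlov conjectured that a smooth projective variety with a full exceptional collection is rational. Brown and Shipman \cite{BS} proved that a surface with a tilting bundle is rational if its points correspond to King-stable modules, or if the bundle is a sum of line bundles. They left the general case as an open question. Lin and Zhang \cite{LZ1,LZ2} treated surfaces with a full exceptional collection in which at most one member is not a line bundle, or which has at most three blocks. In dimensions four and higher the conjecture is false \cite{LZZ}.

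In dimension three a basic test is a standard conic bundle $\pi:Y\to S$. Kuznetsov \cite{Ku} constructed a semiorthogonal decomposition
\[ \bD(Y)=\langle \bD(S,\cB_0),\ \pi^*\bD(S)\rangle, \]
where $\cB_0$ is the sheaf of even Clifford algebras. When $S$ is a minimal rational surface, Bernardara and Bolognesi \cite{BB} showed that $Y$ is rational exactly when $\bD(Y)$ decomposes into exceptional objects and derived categories of curves. Over such a base the intermediate Jacobian decides rationality. Over other bases it does not, since Sarkisov \cite{Sa} found irrational conic bundles with $H^3(Y,\mathbb Z)=0$. We deal with these by studying the noncommutative surface $(S,\cB_0)$ directly.

\begin{definition*}
An \emph{order} on an integral complex projective surface $S$ is a coherent torsion-free $\cO_S$-algebra $\cA$ whose generic fibre is central simple over $\C(S)$. On a smooth birational model $S'$ we put $\Delta_{S'}=\sum_D(1-1/e_D)D$, where $e_D$ is the ramification index of this central simple algebra along the curve $D$.
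\end{definition*}

\begin{definition*}
An object $P\in\Perf(\cA)$ is \emph{silting} if $\Hom(P,P[i])=0$ for $i>0$ and $P$ generates $\Perf(\cA)$ as a thick subcategory.
\end{definition*}

Tilting objects are silting, and so is the sum of suitable shifts of the members of a full exceptional collection.

\begin{introthm}\label{thmA}
Let $\cA$ be an order on $S$ such that $\Perf(\cA)$ has a silting object. Then $S$ is rational, and there is a smooth projective model $S'\to S$ on which $K_{S'}+\Delta_{S'}$ is not pseudoeffective.
\end{introthm}

The divisor $K+\Delta$ is the canonical divisor in the minimal model program for orders \cite{CI}. The case $\cA=\cO_S$ answers the question in \cite{BS}. The case $\cA=\cB_0$ gives our result on threefolds.

\begin{introthm}\label{thmB}
Let $Y\to S$ be a standard conic bundle over a smooth complex projective surface. If $\bD(S,\cB_0)$ has a full exceptional collection, or more generally a silting object, then $Y$ is rational.
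\end{introthm}

This does not settle Orlov's conjecture in dimension three. It applies to collections on $Y$ that refine Kuznetsov's decomposition, and we do not treat decompositions containing curves of positive genus.

The proof of Theorem \ref{thmA} ends with a Riemann--Roch inequality in the spirit of \cite{BS}. The work lies in reaching it without stability. We resolve a general point by $P$ until torsion first appears. Doing this for many points at once produces large matrices that degenerate along moving curves. Every extension between their cokernels which is trivial away from a general point comes from a block triangular matrix. This forces $K+\Delta$ to be negative on the curves. We rely on King's theory of stability \cite{Ki}, the determinantal description of semi-invariants \cite{DW,DZ,SV}, and Langton's method of semistable reduction \cite{La}.

\section{Preliminaries}
We work over $\C$. Let $\eta$ be the generic point of $S$ and let $d^2=\rk\cA$. A sheaf is a coherent right $\cA$-module, and $\Hom$ and $\Ext$ are taken over $\cA$. Ranks, lengths, fibres, $c_1$ and $\chi$ refer to the underlying $\cO$-modules.

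A \emph{model} of $(S,\cA)$ is a birational morphism $S'\to S$ with $S'$ smooth and projective, together with a maximal order containing the image of $\cA$. Every such $S'$ carries one. Perfect complexes pull back to a model, and they are unchanged over a dense open set.

Suppose $S$ is smooth and $\cA$ is maximal. At the generic point of a curve $D$, the radical $\mathfrak r$ of $\cA$ is generated by a normal element and $\mathfrak r^{e_D}=\cA(-D)$. There the trace form identifies $\cA^\vee$ with $\mathfrak r^{1-e_D}$, and torsion-free modules are determined by their rank (see \cite{Re,CI}). In particular, if $V$ is torsion-free then $V^{\oplus d^2}$ is locally free over $\cA$ outside a finite set.

\begin{lem}\label{lem:RR}
Let $S$ be smooth, $\cA$ maximal and $V$ a nonzero torsion-free sheaf.
\begin{enumerate}
\item Let $T$ be a torsion sheaf with a locally projective resolution of length one. Assume that its support has no component in $\Delta$ and avoids a certain finite set depending only on $V$. Then
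\[ \chi(\sHom(V,T))+\chi(\sExt^1(T,V))=-d^{-2}\rk(V)\,(K_S+\Delta)\cdot c_1(T). \]
\item Let $F$ be a general fibre of a fibration of $S$ over a curve, and put $\mu=\chi/\rk$ on $F$. If $T\ne0$ is a torsion-free $\cA|_F$-module, then
\[ \chi(\sHom(V,T))=d^{-2}\rk(V)\rk(T)\left(\mu(T)-\mu(V|_F)-\tfrac12(K_S+\Delta)\cdot F\right). \]
\end{enumerate}
\end{lem}
\begin{proof}
Near the support of $T$, the functor $\sHom(V,-)$ is exact and multiplies lengths by $d^{-2}\rk V$. By Serre duality the second term in (1) is $-\chi(\sHom(V,T\otimes_\cA\cA^\vee)\otimes\omega_S)$. The inclusion $T\subset T\otimes_\cA\cA^\vee$ has colength $\Delta\cdot c_1(T)$. This proves (1).

For (2), comparing $\cA$ with $\cA^\vee$ gives $\mu(\cA|_F)=-\frac12(K_S+\Delta)\cdot F$. This is the case $V=\cA$. In general a multiple of $V|_F$ differs from a free module by modifications at unramified points. A modification of length $\ell$ changes both sides by $d^{-2}\ell\rk T$.
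\end{proof}

We now set up the linear algebra. Fix a finite dimensional vector space $H$ and an integral variety $X$, which we replace by a dense open subset whenever convenient.

\begin{definition}
A \emph{pair} $Z=(U,V)$ consists of a sheaf $U$ on $S$, a sheaf $V$ on $S\times X$, and a map $H\otimes U\boxtimes\cO_X\to V$. Its \emph{fibre} $Z(z)$ at a scheme point $z\in S$ consists of the fibres of $U$ at $z$ and of $V$ at the generic point of $\overline{\{z\}}\times X$.
\end{definition}

Up to shrinking $X$, pairs form a Noetherian abelian category. We always assume that the finitely many sheaves under discussion are flat over $X$. For $U'\subset U$ we write $HU'$ for the subobject of $V$ that it generates.

Fix a rational number $\lambda>0$. On fibres and their subquotients put $\theta=\dim U-\lambda\dim V$, each dimension being taken over its own field. A fibre is
\begin{itemize}
\item \emph{wide} if $\theta>0$ on its nonzero quotients,
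\item \emph{square} if $\theta=0$ on it and $\theta\le0$ on its subpairs,
\item \emph{tall} if $\theta<0$ on its nonzero subpairs.
\end{itemize}
The Harder--Narasimhan filtration gives every fibre a wide subpair, a square subquotient and a tall quotient. These are canonical, so they are $\cA$-stable and compatible with algebraic field extensions. A nonzero square fibre is \emph{simple} if it has no proper nonzero square $\cA$-subpair.

\begin{definition}
A \emph{matrix} is an element $\phi\in(H\otimes\Gamma(\Xi))^w$, where $\Xi$ is an $\cO_X$-module of finite length. It has \emph{shape} $\lambda$ if $\Xi$ has length $\lambda w$. It is \emph{reduced} if $\Xi$ is a sum of residue fields, which we then regard as its rows. On any pair it induces a map
\[ \phi:U^w\to V_\Xi:=\mathrm{pr}_{S*}(V\otimes\Xi). \]
\end{definition}

An \emph{extension} of matrices is given by exact sequences of the modules $\Xi$ and of the spaces $\C^w$, compatible with the maps $\C^w\to H\otimes\Gamma(\Xi)$. Block triangular matrices are examples. Restricting a one-parameter family $\phi_s$ to $\C[s]/(s^n)$ gives a matrix with $nw$ columns which is an iterated extension of copies of $\phi_0$.

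For $\bx=(x_1,\dots,x_m)\in X^m$, let $Z_\bx=(U,\bigoplus V_{x_i})$. This is a pair for the vector space $H^m$, with a point as parameter space, and we use $\lambda/m$ for it. Its matrices are reduced matrices for $Z$. To choose a \emph{general matrix} of shape $\lambda$, take $m$ large and $\bx$ general, repeat each $x_i$ a large and divisible number $r$ of times, and take general entries.

\begin{thm}[\cite{Ki,DW,DZ,SV}]\label{thm:det}
Let $X$ be a point. Fix dimensions with $\theta=0$ and an algebraically closed field containing $\C$, and let $w$ be sufficiently divisible. A representation $H\otimes U\to V$ is square if and only if some matrix of shape $\lambda$ with $w$ columns has nonzero determinant on it. These determinants embed the moduli space of Jordan--H\"older classes of square representations in a projective space.
\end{thm}

When $X$ is a point, call a square fibre at $\eta$ \emph{constant} if its Jordan--H\"older factors over $\overline{\C(S)}$ are defined over $\C$. By Theorem \ref{thm:det}, this means that the ratios of determinants of equal size lie in $\C$.

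\begin{lem}\label{lem:general}
Let $Z$ be a pair of torsion-free sheaves on $W$ and $W\times X$, where $W\subset S$ is integral with generic point $z$.
\begin{enumerate}
\item If $Z(z)$ is wide, square, tall or simple, then so is $Z_\bx(z)$ for $m$ large and $\bx$ general. In the first three cases a general matrix is respectively surjective, bijective or injective at $z$.
\item There is a dense open $W^\circ\subset W$, independent of the matrix, with the following properties. If $Z(z)$ is tall, a general matrix is locally split injective on $W^\circ$ as a map of $\cO_W$-modules. If $Z(z)$ is wide and $X$ is a point, a general matrix is surjective on $W^\circ$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $W^\circ$ so that $U$ is locally free on it, and $V$ is locally free at a general point of $\{y\}\times X$ for each $y\in W^\circ$. The subspaces $U'\subset U|_y$ with $y\in W^\circ$ form a union of Grassmann bundles, say of dimension $c$. Let $\rho(U')$ be the dimension of $HU'\subset V|_{(y,x)}$ for general $x$. Call $x$ exceptional for $U'$ if this dimension is smaller, or if $V$ is not locally free at $(y,x)$.

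The exceptional points for $U'$ lie in a proper closed subset of $X$. Counting dimensions, for general $\bx$ no $U'$ has more than $c$ exceptional points among the $x_i$. So the weight of the subpair of $Z_\bx$ generated by $U'$ is at most $\dim U'-\lambda\rho(U')+O(1/m)$. Strict inequalities between weights therefore persist. This proves the first assertion of (1) in the wide, tall and simple cases. A square fibre is an iterated extension of simple ones.

Suppose $Z(z)$ is tall. After shrinking $W^\circ$ there is an $\epsilon>0$ with $\dim U'\le\lambda(\rho(U')-\epsilon)$ for all $U'\neq0$. Let $u\in(U')^w$ have components spanning $U'$. The vanishing of $\phi(u)$ in the nonexceptional rows imposes at least $r(m-c)\rho(U')$ linear conditions on $\phi$. The pairs $(U',u)$ with given invariants depend on at most
\[ c+w\dim U'\le c+rm(\rho(U')-\epsilon) \]
parameters, which is fewer when $m$ and $r$ are large. This proves (2) in the tall case, and the wide case is its transpose. The rest of (1) follows from (2) and Theorem \ref{thm:det}, applied to $Z_\bx$.
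\end{proof}

\section{Resolving a general point}
The silting object is used only to construct the following data and to control $K_0$.

\begin{definition}
A \emph{system} consists of $H$ and $X$, perfect complexes $\sU$ on $S$ and $\sV$ on $S\times X$, and a map $H\otimes\sU\boxtimes\cO_X\to\sV$. We require a smooth dense open set $S^\circ$ on which $\cA$ is Azumaya and all $\sH^i(\sV_x)$ are torsion-free. We also require finite sets $\Sigma_x\subset S$ for which the following lifting property holds.
\begin{itemize}
\item[(L)] Let $\phi:\sU^w\to\sV_\Xi$ be a reduced matrix with cone $v:\sV_\Xi\to\sN$. Let $p\in S^\circ$ lie outside $\Sigma_x$ for all $x$ in the support of $\Xi$. Let $\sN\to\sN^+\to R$ be a triangle in which $R$ is a finite length sheaf supported at $p$. Let $\phi_1:\sU^{w_1}\to\sV_{\Xi_1}$ be any matrix. Then every $\epsilon:\sV_{\Xi_1}\to R$ with $\epsilon\phi_1=0$ lifts to a map $g:\sV_{\Xi_1}\to\sN^+$ such that $g\phi_1=v\psi$ for some matrix $\psi\in(H\otimes\Gamma(\Xi))^{w_1}$.
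\end{itemize}
The pair of the system is $Z=(\sH^0\sU,\sH^0\sV)$.
\end{definition}

Maps to and from $R$ depend only on a neighbourhood of $p$. Hence a system pulls back to a system on any model. Also $(\sU,\bigoplus\sV_{x_i})$ is a system whose parameter space is a point, and its pair is $Z_\bx$.

Say that a sheaf on $S\times X$ has \emph{moving torsion} if it has torsion on every product of dense open subsets of $S$ and $X$.

\begin{prop}\label{prop:system}
If $\Perf(\cA)$ has a silting object $P$, there is a system whose pair $(U,V)$ is such that $V/HU$ has moving torsion.
\end{prop}
\begin{proof}
Let $X$ be an affine open set in the smooth Azumaya locus of $S$, and let $\sM$ be the family with fibres $\sM_x=\cA\otimes\C(x)$. After shifting $P$ we have $\Hom(P,\sM_x[i])=0$ for $i>0$. We construct triangles $\sV_n\to\sM\to\sQ_n$, starting from $\sV_0=0$, such that
\begin{itemize}
\item $\sV_{n,x}$ is an iterated extension of objects $P[j]$ with $0\le j<n$, and
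\item $\Hom(P[j],\sQ_{n,x})=0$ for $j<n$.
\end{itemize}
Put $\sU_n=P[n-1]$. Shrink $X$ so that the spaces $\Hom(P[n],\sQ_{n,x})$ form a trivial bundle with fibre $H_n$, compatibly with base change. Let $\sV_{n+1}$ be the cone of
\[ H_n\otimes\sU_n\boxtimes\cO_X\to\sQ_n[-1]\to\sV_n. \]
The two conditions for $n+1$ follow from $\Hom(P,P[i])=0$ for $i>0$.

Each $\sM_x$ lies in the thick subcategory generated by $P$. So for very general $x$ and large $n$ we have $\Hom(\sM_x,\sQ_{n,x})=0$, and $\sM_x$ is a summand of $\sV_{n,x}$. Thus some cohomology sheaf of some $\sV_n$ has moving torsion. Choose the least $n$ for which this happens for $\sV_{n+1}$, say in degree $i$. The sequence
\[ H_n\otimes\sH^i\sU_n\to\sH^i\sV_n\to\sH^i\sV_{n+1}\to H_n\otimes\sH^{i+1}\sU_n \]
shows that the cokernel of the first map has moving torsion. Shift everything so that $i=0$, and drop the index $n$. Minimality of $n$ provides $S^\circ$. Put $\Sigma_x=\{x\}$.

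We check (L). The matrix $\phi$ factors through $\sQ_\Xi[-1]$, so $\sV_\Xi\to\sM_\Xi$ extends to a map $f:\sN\to\sM_\Xi$. Its cone is an extension of $\sU^w[2]$ by $\sQ_\Xi$, and $\sV_{\Xi_1}$ has no nonzero map to either. Hence composition with $f$ is surjective on $\Hom(\sV_{\Xi_1},-)$ and injective on $\Hom(\sV_{\Xi_1},-[1])$.

The supports of $R$ and $\sM_\Xi$ are disjoint. So $f$ kills the composite $\sV_{\Xi_1}\to R\to\sN[1]$, which therefore vanishes, and $\epsilon$ has a lift $g$. For the same reason $f$ extends to $\sN^+$. Subtracting a map to $\sN$, we arrange that $fg=0$. Since $\epsilon\phi_1=0$, the map $g\phi_1$ factors through $\sN$. Since $\Hom(\sU,\sU[1])=0$, it equals $v\psi$ for some $\psi:\sU^{w_1}\to\sV_\Xi$. Finally $fv\psi=0$, so $\psi$ factors through $\sQ_\Xi[-1]$. By the definition of $H$, it is a matrix.
\end{proof}

\section{Degeneracy curves}
In this section $S$ is smooth, $\cA$ is maximal, and $Z$ is the pair of a system. Fix $\lambda$. We want to transfer (L) to the square part of $Z$. This requires a careful choice of lattice, for which we use a variant of the torsion class $\mathbf T_\theta$ of \cite{BS}.

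Consider the pairs whose fibres at all points of codimension at most one have no quotient with $\theta<0$. This class is closed under quotients and extensions. Let $Z'\subset Z$ be the largest subpair in it, and put $Z''=Z/Z'$. We decorate the components $U,V$ of a pair in the same way as the pair.

\begin{lem}\label{lem:lattice}
The fibre $Z''(\eta)$ is the tall part of $Z(\eta)$. Outside a finite subset of $S$, the pair $Z''$ has a finite filtration whose factors are torsion-free and generically tall on $S$ or on curves in $S$.
\end{lem}
\begin{proof}
For the first claim it suffices to find a lattice $(L,HL)$ in the kernel of the map from $Z(\eta)$ to its tall part which belongs to our class. Indeed, a sufficiently negative twist of it then maps to $Z$. Any lattice satisfies the condition at all but finitely many curves, because a general matrix is surjective at $\eta$. So we may work at the generic point of one curve. By splitting the Harder--Narasimhan filtration linearly and rescaling its factors, we reduce to a single factor. If $V=0$ on that factor, any lattice will do. Otherwise it is square for some $\lambda'\ge\lambda$.

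We follow Langton. For an $\cA$-lattice $L$ put $\nu(L)=\vol(L)-\lambda'\vol(HL)$, where $\vol$ is length relative to a fixed lattice. An invertible matrix of shape $\lambda'$ maps $L^w$ into a sum of specializations of $HL$, and volume cannot rise under specialization. So $\nu$ is bounded above and attains a maximum. At a maximum the fibre of $(L,HL)$ is square for $\lambda'$, since otherwise the preimage of its wide part would increase $\nu$. This proves the first claim.

By maximality, $Z''$ has no nonzero subpair in our class. So $U''$ has no subsheaf of finite length. Likewise the associated subvarieties of $V''$ are of the form $S\times X$ or $D\times X$ with $D$ a curve. For the same reason, the subpair killed by the ideal of $D$ is generically tall on $D$. Filter the torsion of $Z''$ by the annihilators of the powers of this ideal. Outside a finite set the factors embed locally in the first one, and the lemma follows.
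\end{proof}

Let $Z^+\subset Z'$ be the saturated subpair whose generic fibre is the wide part, and put $Z^0=Z'/Z^+$. This pair is torsion-free, and its fibres in codimension at most one are square.

Choose a curve $\Theta$ containing $S\setminus S^\circ$ and the support of the torsion of $Z''$, and choose a finite set $\Sigma\subset\Theta$. We ask that the $\sH^i\sU$ be locally free off $\Theta$ and have no finite length subsheaves off $\Sigma$. We also ask that $U^0$ be locally projective off $\Sigma$. We may enlarge $\Theta$ and $\Sigma$ before choosing matrices.

\begin{definition}
A matrix $\phi$ of shape $\lambda$ is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] On $Z''$ it is injective off $\Sigma$ and locally split off $\Theta$, and its cokernel has no finite length subsheaf off $\Sigma$.
\item[(G2)] On $Z'$ it is surjective at the generic points of $S$ and $\Theta$.
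\item[(G3)] On $Z^+$ it is surjective off $\Theta$.
\item[(G4)] The divisor $\Gamma_\phi$ of its determinant on $Z^0$ avoids $\Sigma$.
\end{itemize}
We write $T_\phi$ for its cokernel on $Z^0$ over $S\setminus\Sigma$.
\end{definition}

Since $U^0$ is locally free off $\Sigma$, the sheaf $T_\phi$ is pure with support $\Gamma_\phi$. We regard it as a sheaf on $S$. Good matrices are closed under extensions.

For $\Theta$ and $\Sigma$ large enough, a general matrix satisfies (G1) and (G2), by Lemmas \ref{lem:general} and \ref{lem:lattice}. For the last clause of (G1), note that the quotient of a torsion-free sheaf by a locally free subsheaf has no finite length subsheaf.

\begin{lem}\label{lem:key}
Let $\phi_1$ and $\phi$ be good, with $\phi$ reduced. Let $p$ lie outside $\Theta$ and outside the sets $\Sigma_x$ for the rows of $\phi$. Then every $\xi\in\Ext^1(T_{\phi_1},T_\phi)$ that vanishes on $S\setminus\{p\}$ is the class of
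\[ 0\to T_\phi\to T_{\tilde\phi}\to T_{\phi_1}\to0,\qquad \tilde\phi=\begin{pmatrix}\phi&\psi\\0&\phi_1\end{pmatrix}, \]
for some matrix $\psi$.
\end{lem}
\begin{proof}
Write $T=T_\phi$ and $T_1=T_{\phi_1}$, and consider all sheaves off $\Sigma$. As $T$ is pure, $\Ext^1_{\{p\}}(T_1,T)=\Hom(T_1,H^1_p(T))$. So $\xi$ is the pullback, along a map $\epsilon:T_1\to R$, of an extension $0\to T\to T^+\to R\to0$ with $R$ of finite length at $p$.

Let $T'$ and $T_1'$ be the cokernels on $Z'$, and let $\sN$ be the cone of $\phi$. By (G1), $T'$ embeds in $\sH^0\sN$. The quotient $\sH^0\sN/T'$ is an extension of a subsheaf of $(\sH^1\sU)^w$ by the cokernel on $Z''$. So its associated points are among the generic points of $S$ and $\Theta$.

By (G3) we have $T'=T$ near $p$, so $T^+$ determines an extension $T'^+$ of $R$ by $T'$. The class of $T'^+$ lifts to a map $R\to(\tau^{\le0}\sN)[1]$, because $R$ has projective dimension at most two. We obtain a triangle $\sN\to\sN^+\to R$ with $T'^+\subset\sH^0\sN^+$ and
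\[ \sH^0\sN^+/T'^+=\sH^0\sN/T'. \]

By (G1), $T_1'$ is a summand of the cokernel of $\phi_1$ on $Z$ near $p$. Thus $\epsilon$ extends to a map $\sH^0\sV_{\Xi_1}\to R$ that kills the image of $\phi_1$. The cohomology sheaves of $\sV_{\Xi_1}$ have projective dimension at most one at $p$, so this map comes from a morphism $\sV_{\Xi_1}\to R$. Its composite with $\phi_1$ is zero, since $\sU$ has locally free cohomology at $p$. Now (L) provides $g$ and $\psi$.

The map $V'_{\Xi_1}\to\sH^0\sN/T'$ induced by $g$ factors through $T_1'$, because $g\phi_1=v\psi$ and $\psi$ preserves $Z'$. By (G2) the support of $T_1'$ contains no associated point of the target. So this map is zero, and $g$ induces
\[ V'_{\Xi_1}\to T'^+\to T^+. \]
The restriction to $V^+_{\Xi_1}$ lands in $T$ and factors through the cokernel of $\phi_1$ on $Z^+$. That cokernel has finite length by (G2) and (G3), so the restriction is zero. We are left with a map $g:V^0_{\Xi_1}\to T^+$ which lifts $\epsilon$ and satisfies $g\phi_1=v\psi$. Up to the sign of $\psi$, this is the assertion.
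\end{proof}

We first treat the case in which the curves $\Gamma_\phi$ move while the rows stay fixed.

\begin{prop}\label{prop:moving}
Suppose that $X$ is a point and that $Z^0(\eta)$ is not constant for some $\lambda$. Then $K+\Delta$ is not pseudoeffective on some model.
\end{prop}
\begin{proof}
Take $w$ as in Theorem \ref{thm:det}, and pass to a model on which the determinants on $Z^0(\eta)$ define a morphism. Construct $Z^0$ there. Its fibres in codimension one are square, so the determinants have no fixed curve and hence no base point. With Lemma \ref{lem:general}, this shows that general matrices are good and that $\Gamma_\phi$ is nef. We absorb $\Sigma_x$ into $\Theta$.

On a constant saturated subquotient of $Z^0$, the determinants are proportional and have no fixed curve, so they have no zeros. Thus removing constant subpairs and quotients changes neither $T_\phi$ nor Lemma \ref{lem:key}. We replace $Z^0$ by a nonzero subquotient $(U,V)$ whose generic fibre has no constant subpair and no constant quotient. Enlarge $\Sigma$ so that $U$ and $V$ are locally projective off it.

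\emph{Claim. For $p$ in a dense open set, every map from $V$ to a finite length sheaf at $p$ factors as $V\to V^{a_1}\to T_{\phi_1}$, for some good $\phi_1$ with $a_1$ rows.}

Let $\phi$ be good with $a$ rows, and let $\psi$ be a matrix of the same size which is invertible at $p$. Let $\hat T$ be the cokernel of $\phi+s\psi$ over $\hat\cO_p[[s]]$. It is the summand of $\hat V_p^a$ on which $\phi\psi^{-1}$ is topologically nilpotent. Write $\pi:\hat V_p^a\to\hat T$ for the projection. A map from $\hat T$ to a finite length module factors through some $\hat T/s^n\hat T$. This is the completed cokernel of a good matrix, namely the restriction of $\phi+s\psi$ to $\C[s]/(s^n)$. So it suffices to show that finitely many components $\hat V_p\to\hat T$ of such projections together form a split injection. Equivalently, we must show that the common kernel $V_0\subset V|_p$ of all the components is zero.

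Let $\phi'$ be good and invertible at $p$, with $a'$ rows, and let $\chi$ be any matrix of suitable size. The pencil
\[ \begin{pmatrix}\phi+s\psi&\chi\\0&(1+s)\phi'\end{pmatrix} \]
again has cokernel $\hat T$, and the second block of generators maps to it by $-(1+s)^{-1}\pi\chi\phi'^{-1}$. Let $U_0$ be spanned by the components of $\phi'^{-1}(V_0^{a'})$. Varying $\chi$, we find that $HU_0\subset V_0$. Also $\theta(U_0,V_0)\ge0$. So if $V_0\ne0$, then $(U_0,V_0)$ contains a stable square subpair $C$ of the fibre at $p$. Every $\pi$ vanishes on $C$, so every good matrix is invertible on $C$.

For general $p$, the pair $C$ is not one of the constant factors of $(U,V)$, since these admit no nonzero map to the generic fibre. So it is a specialization of a nonconstant geometric factor. Fix a general pencil of matrices. All but finitely many of its members are good, and its determinant on each nonconstant factor has a nonconstant root. For general $p$ this root gives a good matrix which is singular on $C$. This contradiction proves the claim.

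Now let $\phi$ be general and $T=T_\phi$. Choose a general point on each component of $\Gamma_\phi$. Their complement in $\Gamma_\phi$ is affine. So $\Ext^1(V,T)=H^1(\sHom(V,T))$ is spanned by composites $V\to R\to T[1]$ with $R$ supported at one of them. By the claim, such a composite is the pullback to $V$ of a class $\xi\in\Ext^1(T_{\phi_1},T)$ as in Lemma \ref{lem:key}. This pullback vanishes, because $V^{a_1}\to T_{\phi_1}$ lifts to $T_{\tilde\phi}$. Hence
\[ H^1(\sHom(V,T))=0. \]

The conclusion of Lemma \ref{lem:key} is preserved by dualizing over $\cA$ and transposing matrices, and the dual pair has no constant subpair. So the same argument gives $H^1(\sExt^1(T,U))=0$. A general matrix is an isomorphism $U^w\to V^a$ at the generic points of $\Gamma_\phi$, so $H^1(\sExt^1(T,V))=0$ as well. Since $\Hom(V,T)\ne0$, Lemma \ref{lem:RR}(1) gives $(K+\Delta)\cdot\Gamma_\phi<0$.
\end{proof}

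\begin{proof}[Proof of Theorem \ref{thmA}]
The group $K_0(\Perf\cA)$ is generated by the indecomposable summands of the silting object \cite{AI}. So the sheaves $\cA\otimes\C(x)$ have only countably many classes, and every model has trivial Albanese variety. It remains to find a model on which $K+\Delta$ is not pseudoeffective. Then $K$ is not pseudoeffective either, and $S$ is rational by Castelnuovo's criterion.

Take the system of Proposition \ref{prop:system}, pulled back to a model, with pair $Z=(U,V)$. At $\eta$, refine the Harder--Narasimhan filtration of $(U,HU)$ to a filtration by $\cA$-subpairs $(U_i,HU_i)$. Here $HU_0=0$, and the $i$-th factor is simple and square for a number $\lambda_i$, with $\lambda_1\ge\lambda_2\ge\cdots$. By Lemma \ref{lem:general}, the corresponding factors of $Z_\bx$ are simple for $m$ large and $\bx$ general. If one of them is not constant, we conclude by Proposition \ref{prop:moving}. So assume that all are constant.

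\smallskip\noindent\emph{Step 1: finding curves.}
A constant simple fibre equals an isotypic part of its geometric socle. So it has the form $C\otimes_\C E$, with $C$ stable over $\C$ and $E$ the simple $\cA_\eta$-module. Fixing a general $\bx$, we obtain identifications $U_i/U_{i-1}=C_i\otimes E$ with $C_i$ a complex vector space.

Add one more general point $x$. The new factor is also constant, and forgetting $x$ gives an isomorphism with the old one. As $C$ is stable, this isomorphism is a pure tensor. So we can keep the same identifications. For every $x$ in a dense open subset of $X$, the $i$-th factor is therefore a map
\[ H\otimes C_i\otimes E\to C_{i,x}\otimes E \]
induced by a surjection $H\otimes C_i\to C_{i,x}$ of complex vector spaces.

Shrink $S^\circ$ so that the $U_i$ are subbundles, $E$ extends to a bundle, and the identifications are regular. Let $V_i\subset V$ be the saturation of $HU_i$. Then $C_{i,x}\otimes E$ is a locally free subsheaf of the torsion-free sheaf $V_{i,x}/V_{i-1,x}$. So the quotient $G_{i,x}$ is zero or pure of dimension one. If no $G_i$ had moving torsion, $HU$ would be saturated after shrinking $S^\circ$ and $X$. This contradicts the choice of the system.

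Let $\lambda$ be the largest $\lambda_i$ for which $G_i$ has moving torsion. After shrinking, $G_i=0$ when $\lambda_i>\lambda$. Let $\Gamma_x$ be the closure of the union of the supports of the $G_{i,x}$ with $\lambda_i=\lambda$. We may assume that all its components move with $x$. Blowing up a base point of this family lowers $\Gamma_x^2$, which is nonnegative. So we may pass to a model on which it has no base points.

Construct $Z^0$ on this model. On $S^\circ$, a general matrix maps the $i$-th factor onto $\bigoplus_jC_{i,x_j}\otimes E$ whenever $\lambda_i\ge\lambda$, because it does so at $\eta$. Hence it is good, and $\Gamma_\phi$ has support $\bigcup_j\Gamma_{x_j}$.

\smallskip\noindent\emph{Step 2: a vanishing statement.}
Let $\mathcal E\subset\End(U^0_\eta)$ be the $\C$-algebra generated by the entries of all $\phi^{-1}\psi$, where $\phi$ is good and reduced and $\psi$ has the same rows. It preserves the filtration and acts on the factors through $\End(C_i)$. So it has a nilpotent ideal $\mathfrak n$ of finite codimension.

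Choose a filtration $U^0_{\le j}$ by saturated $\mathcal E$-stable subsheaves whose factors are killed by $\mathfrak n$. Stability under $\mathcal E$ means that it extends to a filtration of $Z^0$ by generically square saturated subpairs. Enlarge $\Sigma$ so that the factors of $U^0$ are locally free off it. On each factor $\mathcal E$ acts through a finite dimensional algebra, so its poles lie on a fixed curve. For general $\phi$ that curve contains no component of $\Gamma_\phi$. Thus $\phi^{-1}\psi$ is regular on each factor. In other words, there the image of $\psi$ lies in the image of $\phi$.

Let $j$ be the last index for which a general $\phi$ has nonzero cokernel on the $j$-th factor. Then $T_\phi$ is also the cokernel on $Z^0_{\le j}$. Call a quotient $T_\phi\to\bar T$ \emph{inert} if every $\psi$ maps $U^0_{\le j}$ to zero in $\bar T$. We have just seen that the cokernel on the $j$-th factor is inert. Lemma \ref{lem:key} now gives the following.
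\begin{itemize}
\item[$(*)$] Let $\phi_1$ be an iterated extension of general matrices and let $\bar T$ be inert. Every class $\xi$ as in Lemma \ref{lem:key} maps to zero in $\Ext^1(T_{\phi_1},\bar T)$.
\end{itemize}

\smallskip\noindent\emph{Step 3: the curves are fibres.}
Let $\bar T$ be the cokernel on the $j$-th factor, and let $\phi_1$ be a second general matrix. Then $\Gamma_{\phi_1}$ has no component in common with $\Gamma_\phi$ and avoids any given finite set. Suppose that it meets the support of $\bar T$ at a point $p$. At $p$ the sheaf $T_{\phi_1}$ has projective dimension one, so
\[ \sExt^1(T_{\phi_1},T_\phi)_p\to\sExt^1(T_{\phi_1},\bar T)_p \]
is surjective and nonzero. These stalks are summands of the global $\Ext^1$ groups, which contradicts $(*)$.

So a component of the support of $\bar T$ is disjoint from $\Gamma_{\phi_1}$, and in particular from its own general deformation. Since the irregularity is zero, it moves in a base point free pencil. We obtain a fibration $S\to\PP^1$, and for general $\phi$ all components of $\Gamma_\phi$ are general fibres.

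\smallskip\noindent\emph{Step 4: an inert quotient of least slope.}
After shrinking $X$, the elements of $\mathcal E$ are endomorphisms of the restriction of $U^0$ to the generic fibre of $S\to\PP^1$. So they preserve its Harder--Narasimhan filtration. Refine that filtration by the annihilators of the powers of $\mathfrak n$, and use the result in Step 2. Its factors are semistable on a general fibre, with nonincreasing slopes. Let $\mu_j$ be the slope of the $j$-th factor.

Let $\mu_0$ be the least slope of a torsion-free quotient of $T_\phi|_F$, as $F$ runs over the components of $\Gamma_\phi$. It is the same for all general $\phi$. We claim that on some component $F$ there is an inert torsion-free quotient $\bar T$ of slope $\mu_0$.

Write $\bar U$ for the $j$-th factor of $U^0$. Near a component $F$ of its support, the cokernel on this factor embeds in $\bar U(nF)^w/\bar U^w$. For the least such $n$, it maps onto a nonzero subsheaf of $\bar U^w|_F$. This is an inert quotient of slope at most $\mu_j$. So $\mu_0\le\mu_j$, and the claim holds if equality does. If $\mu_0<\mu_j$, take a semistable quotient of slope $\mu_0$. It receives no nonzero map from $U^0_{\le j}|_F$, so it is inert.

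\smallskip\noindent\emph{Step 5: the inequality.}
Let $(\phi_b)_{b\in B}$ be a general one-parameter family of general matrices, with the rows varying too, and let $\mathcal T$ on $S\times B$ be the family of cokernels. Its support is finite over the preimage in $S$ of a dense open subset of $\PP^1$. There its direct image is torsion-free. Extend this to a torsion-free sheaf $G$ on $S$. Take $\phi=\phi_b$ for general $b$, and take $F$ and $\bar T$ from Step 4.

Only finitely many $\Gamma_{\phi_{b'}}$ contain $F$, and these $\phi_{b'}$ are again general. Let $\phi_1$ be the restriction of the family to a high order neighbourhood of these points of $B$. Near $F$ there is a surjection $G\to T_{\phi_1}$. For high enough order it is an isomorphism modulo any given power of the ideal of $F$. This has three consequences.

First, $\Hom(G,\bar T)\ne0$.

Second, $G|_F$ is an iterated extension of quotients of the sheaves $T_{\phi_{b'}}|_F$. Therefore $\mu(G|_F)\ge\mu_0=\mu(\bar T)$.

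Third, $\Ext^1(G,\bar T)=0$. To see this, let $T$ be the summand of $T_\phi$ supported on $F$, and choose a general $p\in F$. Each class in $\Ext^1(G,T)$ is a composite $G\to R\to T[1]$ with $R$ of finite length at $p$, and $G\to R$ factors through $T_{\phi_1}$. By $(*)$ the map $\Ext^1(G,T)\to\Ext^1(G,\bar T)$ is zero. It is also surjective, because $G$ is locally projective near the curve $F$.

So $\chi(\sHom(G,\bar T))>0$, and Lemma \ref{lem:RR}(2) gives $(K+\Delta)\cdot F<0$. As $F$ is nef, $K+\Delta$ is not pseudoeffective.
\end{proof}

\section{Conic bundles}
A conic bundle $Y\to S$ is \emph{standard} if it is flat, $Y$ and $S$ are smooth and projective, and the relative Picard number is one. Its discriminant $D$ is then a nodal curve. The algebra $\cB_0$ is a maximal order of finite global dimension, ramified with index two exactly along $D$ (see \cite{AM,Sa}). Thus $\bD(S,\cB_0)=\Perf(\cB_0)$ and $\Delta=\frac12D$.

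\begin{proof}[Proof of Theorem \ref{thmB}]
By Theorem \ref{thmA}, $S$ is rational and $K_{S'}+\Delta_{S'}$ fails to be pseudoeffective on some model. The pair $(S,\frac12D)$ is canonical, so $K_{S'}+\Delta_{S'}$ is the pullback of $K_S+\frac12D$ plus an effective divisor. Therefore $2K_S+D$ is not pseudoeffective.

The group $K_0(Y)=K_0(S)\oplus K_0(\Perf\cB_0)$ is finitely generated. The Abel--Jacobi map of a uniruled threefold is surjective, so $b_3(Y)=0$. Computing the topological Euler characteristic fibre by fibre gives $b_3(Y)=D\cdot(K_S+D)$. Hence $D\cdot(K_S+D)=0$.

Run the minimal model program for $(S,\frac12D)$, as in \cite{CI}. Let $E$ be an irreducible curve with $E^2<0$ and $(2K_S+D)\cdot E<0$. If $E\not\subset D$, then $E$ is a $(-1)$-curve with $D\cdot E\le1$. If $E\subset D$, put $n=E\cdot(D-E)$. Then
\[ 0>(2K_S+D)\cdot E=4p_a(E)-4-E^2+n, \]
so $E\cong\PP^1$. The residue of the Brauer class defines a connected double cover of $E$, branched only at points of $D-E$. So $n\ge2$, which forces $n=2$ and $E^2=-1$. In both cases, contracting $E$ leaves $S$ smooth, leaves the ramification curve nodal, and preserves $D\cdot(K_S+D)$.

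Since $2K_S+D$ is not pseudoeffective, the program ends with a Mori fibre space. Either $S$ is a $\PP^1$-bundle over $\PP^1$ whose fibres meet $D$ in at most three points, or $S=\PP^2$ and $\deg D\in\{0,3\}$. In the second case take a general pencil of lines. In both cases $\C(Y)$ is the function field of a conic bundle surface over $\C(t)$, with base $\PP^1$ and at most three singular geometric fibres. This surface has $K^2\ge5$, and it has a rational point by Tsen's theorem. It is therefore rational over $\C(t)$ \cite{Is}, and $Y$ is rational.
\end{proof}

\begin{example}
Let $S$ be a Halphen surface of index $m\ge2$ and let $D\in|-mK_S|$ be a smooth fibre. A connected \'etale double cover of $D$ determines a standard conic bundle $Y\to S$ with discriminant $D$. Here $b_3(Y)=0$. As $D$ is connected, the Artin--Mumford obstruction \cite{AM} vanishes too. However, $2K_S+D=-(m-2)K_S$ is pseudoeffective. The first paragraph of the proof shows that $\bD(S,\cB_0)$ has no full exceptional collection and no tilting object.
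\end{example}

\end{document}
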